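\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\p{{\mathfrak p}}
\def\m{{\mathfrak m}}
\def\sm{\widehat{\sigma}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}

\title{Growth of the average four-genus of two-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We show that the average topological four-genus of two-bridge knots with crossing number~$c$ is asymptotic to a positive multiple of~$\sqrt{c}$. The main step is that, for every knot with cyclic Alexander module, the topological four-genus exceeds the Levine--Tristram signature bound by at most six. For the average smooth four-genus, we obtain the upper bound $(\frac12+o(1))\,c/\log_2 c$.
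\end{abstract}

\maketitle

\section{Introduction}

A knot $K \subset S^3$ has two 4-genera, $g_4(K)$ and $g_t(K)$. They are the least genus of a smooth, respectively locally flat, oriented surface in~$D^4$ bounded by~$K$, and they satisfy $g_t \leq g_4 \leq g$, where $g$ is the Seifert genus. No formula for either is known for 2-bridge knots, but both are small on average. Baader, Kjuchukova, Lewark, Misev and Ray proved that the mean of $g_4/g$ over large 2-bridge knots tends to zero~\cite{BKLMR}. Cohen, Lowrance, Madras and Raanes then placed the mean 4-genus in crossing number~$c$ between $\sqrt{c/2\pi}-o(1)$ and $9.75\,c/\log c$ (see~\cite{CLMR}, and~\cite{BCD} for the distribution of the signature, which is the source of the lower bound). They state these bounds for~$g_t$; their surfaces, which are modelled on those of~\cite{BKLMR}, are smooth.

In this paper, we close that gap for~$g_t$ and lower the upper bound for~$g_4$. We measure the \emph{size}~$N$ of a 2-bridge knot in one of two ways. Either $N=n$ is half the number of crossings of its even 4-plat diagram, as in~\cite{BKLMR}, or $N=c$ is its crossing number, as in~\cite{CLMR}. Put $(q,\mu)=(3,\frac32)$ in the first case and $(q,\mu)=(2,2)$ in the second, and write $\langle\,\cdot\,\rangle_N$ for the mean over all 2-bridge knots of size~$N$.

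\begin{theorem}\label{thm-top}
For each of the two sizes there is a constant $\kappa \in (0,\infty)$ with
$$\lim_{N \to \infty} \frac{\langle g_t \rangle_N}{\sqrt N}=\kappa, \qquad
\lim_{N \to \infty} \sqrt{N} \left\langle \frac{g_t}{g} \right\rangle_N=2\mu\kappa.$$
\end{theorem}

\begin{theorem}\label{thm-smooth}
For each of the two sizes,
$$\langle g_4 \rangle_N \leq \Bigl(\frac12+o(1)\Bigr)\frac{N}{\log_q N}, \qquad
\left\langle \frac{g_4}{g} \right\rangle_N \leq \frac{\mu+o(1)}{\log_q N}.$$
\end{theorem}

Theorem~\ref{thm-smooth} divides the leading constant of~\cite{CLMR} by more than~19. It does not improve the order of magnitude, and the growth rate of $\langle g_4 \rangle_N$ remains open. Theorem~\ref{thm-top} comes from an estimate that holds for all knots. Let $V$ be a Seifert matrix of~$K$, and put
$$H_K(t)=(1-t)V+(1-t^{-1})V^T.$$
The Levine--Tristram signature $\sigma_\omega(K)$ is the signature of $H_K(\omega)$. Let $\sm(K)$ be the maximum of $|\sigma_\omega(K)|$ over those $\omega \in S^1$ that are not roots of the Alexander polynomial~$\Delta$; this is an even number. Let $r(K)$ be the least number of generators of the Alexander module over~$\Z[t^{\pm1}]$.

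\begin{theorem}\label{thm-all}
Every knot $K$ satisfies
$$\sm(K) \leq 2g_t(K) \leq \sm(K)+3r(K)+10.$$
In particular, $g_t(K) \leq \frac12\sm(K)+6$ if the Alexander module is cyclic.
\end{theorem}

The first inequality is classical (see~\cite{Pow} for locally flat surfaces). The Alexander module is cyclic whenever the knot group has two generators, so the last statement covers 2-bridge knots and torus knots. For the torus knot $T(a,b)$, the lattice point formula in~\cite{Lit} gives $\sm=ab/2+O(a+b)$. Hence $g_t/g \to \frac12$ as $a,b \to \infty$. This limit was known to lie between $\frac12$ and~$\frac{14}{27}$~\cite{BBL}.

We describe 2-bridge knots by \emph{words} $w=(b_1,\ldots,b_m)$ of non-zero integers. Plumb $m$ unknotted annuli in a row, the $i$-th with $b_i$ full twists, and let $K(w)$ be the boundary. We use two standard facts (see~\cite{BKLMR}, where $a_i=\pm(-1)^ib_i$, and Section~2 of~\cite{CKLSV}):
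\begin{enumerate}
\item the 2-bridge knots are the $K(w)$ with $m$ even; the knot determines $w$ up to reversal, and its mirror image is $K(-w)$;
\item such a knot has $g=m/2$, $n=\sum |b_i|$ and $c=2n-\#\{i : b_ib_{i+1}>0\}$, and it has a Seifert matrix with diagonal~$w$, ones directly above the diagonal, and zeros elsewhere.
\end{enumerate}
The formulas for $n$ and $c$ define the size of words of odd length as well.

We pass from signatures to surfaces by way of Livingston's Witt rank~$\rho(K)$, the least rank of a Hermitian form over $\Q(t)$ that is Witt equivalent to~$H_K$. Livingston showed that the signature function determines the rank of four times a Witt class~\cite{Liv}; we need to control the class itself. Theorems~\ref{thm-top} and~\ref{thm-all} rest on three statements.

\begin{lemma}\label{lem-1}
The ratio $\langle \sm \rangle_N/\sqrt{N}$ converges to a positive real number.
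\end{lemma}

\begin{lemma}\label{lem-2}
Every knot satisfies $\rho(K) \leq \sm(K)+r(K)+4$.
\end{lemma}

\begin{lemma}\label{lem-3}
Every knot satisfies $2g_t(K) \leq \rho(K)+2r(K)+6$.
\end{lemma}

Lemmas~\ref{lem-2} and~\ref{lem-3} give Theorem~\ref{thm-all}, which together with Lemma~\ref{lem-1} gives the first limit in Theorem~\ref{thm-top}. We will see in the next section that $g=N/2\mu+O(N^{3/5})$, except for a proportion of knots that decays faster than any power of~$N$. In both Theorem~\ref{thm-top} and Theorem~\ref{thm-smooth}, the second assertion therefore follows from the first.

\section{Proof of Lemma~\ref{lem-1}: Average maximal signature}\label{sec-sig}

\subsection*{Random words}
Define a stationary random sequence $b_1,b_2,\ldots$ by the following independent choices. The sign of $b_1$ is uniform. For the size~$n$, let $\PP(|b_i|=j)=2\cdot 3^{-j}$ and $\PP(b_ib_{i+1}>0)=\frac12$. For the size~$c$, let $\PP(|b_i|=j)=3\cdot 4^{-j}$ and $\PP(b_ib_{i+1}>0)=\frac23$. A given word of size~$N$ is a prefix of the sequence with probability $3^{-N}$, respectively $\frac32\, 2^{-N}$. Let $G$ be the event that some prefix of even length~$M$ has size~$N$. Given~$G$, this prefix is uniformly distributed among the words of even length and size~$N$.

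From the second letter on, the increments of the size are independent and identically distributed, with mean~$\mu$ and exponential tails. Let $m_\pm$ be even integers closest to $N/\mu \pm N^{3/5}$. By Bernstein's inequality, outside an event whose probability decays faster than any power of~$N$, the first $m_-$ letters have size at most $N-\sqrt N$ and the first $m_+$ letters have size greater than~$N$. All the quantities we average are at most~$N$, so we may disregard that event. In particular, we may assume $m_- \leq M \leq m_+$ on~$G$. The renewal theorem, applied to pairs of letters, gives
\begin{equation}\label{eq-renewal}
\PP(G \mid b_1,\ldots,b_{m_-}) \longrightarrow \frac{1}{2\mu},
\end{equation}
uniformly over prefixes of size at most $N-\sqrt N$. Thus $\PP(G) \to 1/2\mu$, and the number of words of even length and size~$N$ is of order~$q^N$. Only $O(q^{N/2})$ of them equal their reverse up to sign. By Fact~(1), we may therefore average over words in place of knots, whether or not mirror images are identified.

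A \emph{block} is an interval of consecutive letters, and its \emph{shape} is the corresponding word up to an overall sign. Fix $j$ disjoint blocks, numbered from left to right, and condition on their shapes. Let $\varepsilon_i$ be the sign of the first letter of the $i$-th block. Then $\varepsilon_1,\varepsilon_1\varepsilon_2,\ldots,\varepsilon_{j-1}\varepsilon_j$ are independent; the first is uniform, and the others have means in $[-\frac13,\frac13]$. For $x \in \R^j$, the $i$-th increment of the Doob martingale of $\sum \varepsilon_ix_i$ is thus bounded by $2\sum_{k \geq i}3^{i-k}|x_k|$. These bounds form a vector of Euclidean norm at most~$3|x|$. The Azuma--Hoeffding inequality and the orthogonality of the increments yield
\begin{equation}\label{eq-subg}
\E \exp\Bigl(\sum \varepsilon_ix_i\Bigr) \leq \exp\bigl(\tfrac92|x|^2\bigr), \qquad \E\Bigl(\sum \varepsilon_ix_i\Bigr)^2 \leq 9|x|^2.
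\end{equation}

Write $\|\cdot\|$ for the essential supremum norm on $(0,2)$, and $C$ for absolute constants. Let $f_1,\ldots,f_j$ be step functions on $(0,2)$ that depend only on the shapes, each with $\|f_i\| \leq 1$ and at most $\ell \geq 1$ jumps. We claim that
\begin{equation}\label{eq-chain}
\E\,\Bigl\|\sum \varepsilon_if_i\Bigr\| \leq C\sqrt{j\log 2\ell}.
\end{equation}
Indeed, the squared distance between two points of the path $\lambda \mapsto (f_i(\lambda))_i$ in~$\R^j$ is at most four times the number of jumps between them. There are at most $j\ell$ jumps in all, so the path is covered by at most $1+4\ell/\delta^2$ sets of diameter at most~$\delta\sqrt j$. By~\eqref{eq-subg}, Dudley's entropy inequality applies (Section~8.1 in~\cite{Ve}). It bounds the left side of~\eqref{eq-chain} by $C\sqrt j\,\bigl(1+\int_0^2\sqrt{\log(1+4\ell/\delta^2)}\,d\delta\bigr)$, which proves the claim.

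\subsection*{Words of fixed length}
For a word~$w$ of length~$m$, let $\sigma_w(\lambda)$ be the signature of the tridiagonal matrix with diagonal~$\lambda w$ and ones on both adjacent diagonals. For even~$m$ and $\lambda=|1-\omega|>0$, this matrix is congruent to $H_{K(w)}(\omega)$ by Fact~(2). Hence $\sm(K(w))=\|\sigma_w\|$. The determinant of the matrix has degree~$m$ in~$\lambda$, so $\sigma_w$ has at most $m$ jumps. Moreover, $\sigma_{-w}=-\sigma_w$, appending a letter changes $\sigma_w$ by at most one, and
$$\|\sigma_{ww'}-\sigma_w-\sigma_{w'}\| \leq 2.$$
The last inequality holds because the two matrices being compared differ by a matrix with one positive and one negative eigenvalue. It is an instance of the quasi-additivity of signatures studied in~\cite{GG}.

Let $\sigma_m$ be the function associated with $(b_1,\ldots,b_m)$. Cut this word into blocks of length~$2^k$, the last possibly shorter, and let $S_k$ be the sum of their signature functions. Then $S_0=\sum \sign b_i$, and $S_k=\sigma_m$ for large~$k$. The difference $S_{k+1}-S_k$ is a sum of at most $m/2^k$ functions $\sigma_{ww'}-\sigma_w-\sigma_{w'}$, belonging to disjoint blocks~$ww'$. Each of them is bounded by~$2$, has at most $2^{k+2}$ jumps, and changes sign with its block. By~\eqref{eq-chain},
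$$\E\|S_{k+1}-S_k\| \leq C\sqrt{m(k+1)2^{-k}}.$$
These bounds are summable in~$k$. Therefore
\begin{equation}\label{eq-dyadic}
\E\|\sigma_m\| \leq C\sqrt m, \qquad \E\|\sigma_m-S_k\| \leq \eta_k\sqrt m,
\end{equation}
where $\eta_k$ is independent of~$m$ and tends to zero.

Now fix $k$ and an integer~$R$. Let $S_{k,R}$ be the part of $S_k$ coming from blocks of full length whose letters all lie in $[-R,R]$. By~\eqref{eq-chain} and Jensen's inequality,
$$\E\|S_k-S_{k,R}\| \leq 2^k+C_k\sqrt{m\,\PP(|b_1|>R)},$$
with $C_k$ depending only on~$k$. If letters are truncated at $\pm(R+1)$, the successive blocks form a finite stationary Markov chain with positive transition probabilities. The function $S_{k,R}$ is a sum along this chain, with mean zero and with values in a fixed finite-dimensional space. By the central limit theorem for such chains, $S_{k,R}/\sqrt m$ converges in distribution. Its second moments are bounded by~\eqref{eq-subg}, so $\E\|S_{k,R}\|/\sqrt m$ converges. Letting first $R$ and then $k$ tend to infinity, we find that $\E\|\sigma_m\|/\sqrt m$ has a finite limit~$\gamma$.

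For $\lambda$ close to~$2$, diagonal dominance gives $\sigma_m(\lambda)=S_0$. Since $S_0/\sqrt m$ is asymptotically normal, with variance $1$ for the size~$n$ and $2$ for the size~$c$, we have $\gamma>0$.

\subsection*{Words of fixed size}
For $m_- \leq m \leq m_+$, let $\tau_m$ be the signature function of $(b_{m_-+1},\ldots,b_m)$, so that $\|\sigma_m-\sigma_{m_-}\| \leq 2+\|\tau_m\|$. Choose $O(N^{3/20})$ values of~$m$ such that every other value is within $N^{9/20}$ of one of them. Applying~\eqref{eq-dyadic} to the chosen values gives
$$\E \max_m \|\tau_m\|=O\bigl(N^{9/20}+N^{3/20}N^{3/10}\bigr)=o(\sqrt N).$$
Together with~\eqref{eq-renewal}, this proves Lemma~\ref{lem-1}:
$$\langle \sm \rangle_N=\E\bigl(\|\sigma_{m_-}\| \bigm| G\bigr)+o(\sqrt N)=\gamma\sqrt{N/\mu}+o(\sqrt N).$$

\section{Proof of Lemma~\ref{lem-2}: Witt rank}

Put $x=t+t^{-1}$ and $d=x^2-4$. For a field $k$ of characteristic zero, $k(t)=k(x)(\sqrt d)$, and $k(x)$ is the fixed field of the involution $t \mapsto t^{-1}$. All forms in this section are non-singular. Squares in $k(x)$ and the elements $2\pm x$ are norms from~$k(t)$. Every Hermitian form over $k(t)$ therefore has a diagonalisation $\langle a_1,\ldots,a_m\rangle$ with all $a_i \in k[x]$ squarefree and prime to~$d$.

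For $k=\Q$, the \emph{signature function} $\sum \sign a_i$ on $(-2,2)$, taken up to finitely many values, is an invariant of the Witt class. That of $H_K$ is bounded by $\sm=\sm(K)$. Its jumps have size at most $2r$, where $r=r(K)$, since $H_K(\omega)$ has nullity at most~$r$ for $\omega \neq 1$. Lemma~\ref{lem-2} thus follows from two statements about Hermitian forms over~$\Q(t)$:
\begin{enumerate}
\item[(i)] some form of rank at most $\sm+r$ has the signature function of~$H_K$;
\item[(ii)] every form with zero signature function is Witt equivalent to a form of rank four.
\end{enumerate}
The first is a case of the Br\"ocker--Prestel principle for weak isotropy~\cite{Br,Pr} and is close to Livingston's theorem; we include a direct proof. The proof of the second follows the pattern of the Hasse--Minkowski theorem and of Pourchet's work on sums of squares in~$\Q(x)$~\cite{Pou}. Suresh has a related result on symbols for curves over totally imaginary number fields~\cite{Su}.

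\subsection*{Proof of (i)}
Suppose that $\langle a_1,\ldots,a_m\rangle$, normalised as above, has the signature function of~$H_K$ and that $m>\sm+r$. We will lower the rank by two. Let $D$ be the product of the monic irreducible polynomials in $\Q[x]$ that divide more than $r$ of the~$a_i$, and put $a_i'=Da_i/\gcd(D,a_i)^2$.

At every $\xi \in [-2,2]$, both signs occur among the numbers~$a_i'(\xi)$. Indeed, if $D(\xi)\neq0$, then at least $m-r>\sm$ of them are non-zero. The sum of their signs is, up to sign, the mean of the one-sided limits of the signature function at~$\xi$. If $D(\xi)=0$, then more than $r$ of them are non-zero, and the sum of their signs is, up to sign, half the jump at~$\xi$.

The equation $\sum a_i'f_i=0$ can therefore be solved by positive continuous functions near each point, and hence on all of $[-2,2]$ by a partition of unity. Approximate the $f_i$ closely by polynomials $p_i \in \Q[x]$, and set
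$$u_i=p_i\sum_j (a_j')^2-a_i'\sum_j a_j'p_j.$$
Then $u_i>0$ on $[-2,2]$ and $\sum a_i'u_i=0$. The form $\langle a_1u_1,\ldots,a_mu_m\rangle$ has the same signature function as before. It is isometric to $D\langle a_1'u_1,\ldots,a_m'u_m\rangle$, so it is isotropic and splits off a hyperbolic plane. This proves~(i).

\subsection*{Residues}
We refer to~\cite{Sch} for the basic theory of forms. By Jacobson's theorem, a Hermitian form $\langle a_1,\ldots,a_m\rangle$ is isotropic, or hyperbolic, exactly when its \emph{trace form} is. The latter is the quadratic form $\langle 1,-d\rangle\otimes\langle a_1,\ldots,a_m\rangle$ over~$k(x)$. Call a Hermitian form $\varphi$ of rank $2m$ \emph{special} if $(-1)^m\det\varphi$ is a norm. An example is
$$[a,b]=\langle 1,-a,-b,ab\rangle.$$
The trace form of a special form lies in the third power $I^3$ of the fundamental ideal. For $\theta$ algebraic over~$k$, its second residue form at the minimal polynomial of~$\theta$ then lies in $I^2k(\theta)$~\cite{Mi}. Let $\partial_\theta\varphi \in \mathrm{Br}\,k(\theta)$ be the Clifford invariant of this residue. It is additive, is compatible with extensions of~$k$, and vanishes for almost all~$\theta$.

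Given a non-zero $a \in k[x]$, call $f \in k[x]$ \emph{$a$-admissible} if $f$ is prime to $ad$ and the quaternion algebra $(a(\theta),d(\theta))$ splits over $k(\theta)$ at every root $\theta$ of~$f$. We need three facts.

\smallskip
(A) \emph{Let $a,b,d$ be pairwise coprime polynomials. If $\theta$ is a root of odd order of one of them, then $\partial_\theta[a,b]$ is the quaternion class formed by the values of the other two at~$\theta$. Otherwise $\partial_\theta[a,b]=0$.}

This is read off from the trace form $\langle1,-d\rangle\otimes\langle1,-a\rangle\otimes\langle1,-b\rangle$.

\smallskip
(B) \emph{Let $\varphi$ be special with all $\partial_\theta\varphi=0$. If $k=\Q_p$, or if $k=\Q$ and the signature function vanishes, then $\varphi$ is hyperbolic.}

For $k=\Q$, the trace form has signature zero on $|x|>2$ automatically, and the signature of its residue at a real point is, up to sign, half the jump of its signature there. A vanishing signature function thus forces all residues to have signature zero at all real places. In both cases, the classification of forms over local fields and number fields now shows that all residues are hyperbolic. By Milnor's exact sequence for $W(k(x))$~\cite{Mi}, the trace form comes from~$W(k)$. It is hyperbolic over $k((1/x))$, where $d$ is a square, and $W(k)$ injects into the Witt group of that field. This proves~(B).

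\smallskip
(C) \emph{For $k=\Q_p$ or $\R$, being $a$-admissible is an open condition on the polynomials of degree at most any given bound.}

Being prime to $ad$ is open. Suppose that $f_j \to f$, where $f$ is admissible and the algebra does not split at a root $\theta_j$ of~$f_j$. There are only finitely many extensions of $k$ of bounded degree. We may thus assume that $k(\theta_j)=k'$ is fixed and that $\theta_j \to \theta$ in~$\mathbb{P}^1(k')$. If $\theta=\infty$, then $d(\theta_j)=\theta_j^2(1-4\theta_j^{-2})$ is eventually a square. Otherwise $f(\theta)=0$, and $a(\theta_j)$, $d(\theta_j)$ eventually lie in the square classes of $a(\theta)$, $d(\theta)$ in~$k'$. In either case the algebra at $\theta_j$ splits, a contradiction.

\subsection*{Proof of (ii)}
Let $h$ have zero signature function. Its rank is an even number~$2m$, and $\delta=(-1)^m\det h$ is positive almost everywhere on $(-2,2)$. Hence $\varphi=\langle1,-\delta\rangle\perp-h$ is special, with zero signature function. We will find $a,b \in \Q[x]$ such that $\varphi$ is Witt equivalent to $[a,b]$. Then $h$ is Witt equivalent to $\langle-\delta,a,b,-ab\rangle$, as required.

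Let $\Pi \in \Q[x]$ be the product of the distinct minimal polynomials of the $\theta\neq\pm2$ with $\partial_\theta\varphi\neq0$. A Brauer class over a number field vanishes at almost all places. So, by~(B), $\varphi$ is hyperbolic over $\Q_p(t)$ for all primes $p$ outside a finite set~$S$.

\smallskip
\emph{Step 1: local solutions.} Let $p \in S$. By Leep's theorem~\cite{Le}, which includes $p=2$, every quadratic form of dimension at least nine over $\Q_p(x)$ is isotropic. Hermitian forms of rank five over $\Q_p(t)$ are therefore isotropic. It follows that $\varphi$ is Witt equivalent over $\Q_p(t)$ to a special form of rank four that represents~$1$. Such a form is $[a_p,b_p]$, for some $a_p,b_p \in \Q_p[x]$ that are squarefree and prime to~$d$. We claim that one can arrange
\begin{equation}\label{eq-normal}
a_p=\Pi f_p \ \text{ with } f_p \in \Q_p[x], \qquad a_pb_pd \ \text{ squarefree}.
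\end{equation}

Let $P$ be an irreducible factor of $\Pi$ over~$\Q_p$. On some vector of polynomials, the trace form of $\langle a_p,b_p,-a_pb_p\rangle$ takes a value divisible by $P$ exactly once. This is clear if $P$ divides $a_pb_p$. If not, the reduction modulo~$P$ is a non-singular form of dimension six over a $p$-adic field. It has an isotropic vector, and a suitable lift of that vector will do. By the Chinese remainder theorem, one value $a'$ works for all~$P$. Comparing determinants gives $\langle a_p,b_p,-a_pb_p\rangle\cong\langle a',b',-a'b'\rangle$ for some~$b'$. After removing squares and factors $2\pm x$ from $a'$ and~$b'$, we may thus assume that $\Pi$ divides~$a_p$.

Next, $[a_p,b_p]$ is unchanged when $b_p$ is multiplied by a non-zero value of $\langle1,-a_p\rangle$. If $s=\gcd(a_p,b_p)$ is not constant, we use the value $1-a_p/s^2$. The result $(b_p/s)(s-a_p/s)$ is a polynomial prime to~$a_p$. Removing squares and factors $2\pm x$ once more gives~\eqref{eq-normal}.

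\smallskip
\emph{Step 2: the choice of $a$.} The invariants of $\varphi$ vanish at the roots of~$f_p$, so $f_p$ is $b_p$-admissible by~(A). By weak approximation, choose $f \in \Q[x]$ close to $f_p$ for every $p \in S$; if $S$ is empty, take $f=1$. If the approximation is close enough, then $f$ is prime to~$\Pi$, it is $b_p$-admissible by~(C), and $f(\theta)/f_p(\theta)$ is a square in $\Q_p(\theta)$ at every root $\theta$ of~$b_pd$. By~(A), the forms $[\Pi f,b_p]$ and $[\Pi f_p,b_p]$ have the same invariants.

Let $a$ be $\Pi f$ with its square factors removed; it is still divisible by~$\Pi$. Put $b_v=1$ at all places $v \notin S$, including the real one. Then
\begin{equation}\label{eq-local}
\partial_\theta\varphi=\partial_\theta[a,b_v] \quad \text{over } \Q_v, \text{ for all } v \text{ and } \theta.
\end{equation}
At the real place this holds because the residues of $\varphi$ have signature zero. Since $\Pi$ divides~$a$, it follows from~\eqref{eq-local} and~(A) that each $b_v$ is $a$-admissible.

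\smallskip
\emph{Step 3: the choice of $b$ modulo $ad$.} Put $e=a+d$, and let $\theta$ be a root of~$ad$. By~\eqref{eq-local} and~(A), the class $\partial_\theta\varphi \in \mathrm{Br}\,\Q(\theta)$ is everywhere locally of the form $(e(\theta),b_v(\theta))$. By the Brauer--Hasse--Noether theorem, it is split by adjoining $\sqrt{e(\theta)}$. Hence there is a polynomial $\beta \in \Q[x]$, prime to~$ad$, with
$$\partial_\theta\varphi=(e(\theta),\beta(\theta)) \quad \text{at all roots $\theta$ of $ad$}.$$
Comparing the two expressions, we find for each $v$ polynomials $u_0,u_1 \in \Q_v[x]$ with $\beta/b_v\equiv u_0^2-eu_1^2$ modulo~$ad$. The polynomial
$$F_v=u_0^2-du_1^2-au_1^2+ad$$
is prime to~$ad$. At each of its roots, the norm form $\langle1,-d,-a,ad\rangle$ has the isotropic vector $(u_0,u_1,u_1,1)$, so $F_v$ is $a$-admissible. Therefore $F_vb_v$ is an $a$-admissible polynomial of the form $\beta+ady_v$, with $y_v \in \Q_v[x]$.

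\smallskip
\emph{Step 4: the choice of $b$.} Call an odd prime $p$ \emph{good} if $a$ and $\beta$ lie in $\Z_p[x]$, and $\beta$ and $ad$ generate the unit ideal there. Almost all primes are good. For good~$p$, the polynomial $\beta+ady$ is $a$-admissible for every $y \in \Z_p[x]$. Indeed, at a non-integral root, $d(\theta)$ is a square. At an integral root, $a(\theta)$ and $d(\theta)$ are units, so their Hilbert symbol is trivial.

We also need a prime at which there is no condition. If $\alpha=\tau+\tau^{-1}$, then $x-\alpha=-\tau^{-1}(t-\tau)(t^{-1}-\tau)$. So $a$ is a norm from $k[t^{\pm1}]$ for some number field~$k$. Choose a prime $p_0$ such that $k$ embeds in~$\Q_{p_0}$. Then $a$ has the form $A^2-dB^2$ with $A,B \in \Q_{p_0}[x]$, and every polynomial prime to $ad$ is $a$-admissible over~$\Q_{p_0}$.

Apply strong approximation away from $p_0$ to each coefficient. This gives $y \in \Q[x]$ that is integral at all good primes other than~$p_0$, and close to $y_v$ at the finitely many remaining places $v\neq p_0$. By~(C), $b=\beta+ady$ is $a$-admissible over every~$\Q_v$. By Brauer--Hasse--Noether, it is $a$-admissible over~$\Q$. Now (A) shows that $\partial_\theta[a,b]=\partial_\theta\varphi$ for all~$\theta$.

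Finally, the trace form of $[a,b]$ has signature $0$ or $8$ at almost every real point, and signature~$0$ for $|x|>2$. A jump at $\theta$ would make $\partial_\theta[a,b]=\partial_\theta\varphi$ non-trivial over~$\R$, which it is not. So $[a,b]$ has zero signature function, and $\varphi\perp-[a,b]$ is hyperbolic by~(B). This proves (ii), and with it Lemma~\ref{lem-2}.

\section{Proof of Lemma~\ref{lem-3}: Topological 4-genus}

Put $\Lambda=\Z[t^{\pm1}]$ and $r=r(K)$. Our only four-dimensional input is the following part of Theorem~1.1 of Feller and Lewark~\cite{FL}, which builds on Freedman's disc theorem and on work of Borodzik and Friedl~\cite{BF}:

\smallskip
\emph{If the Blanchfield pairing of $K$ is presented by a Hermitian matrix $A(t)$ of size $2m$ over~$\Lambda$, and $A(1)$ has signature zero, then $K$ bounds a locally flat oriented surface of genus $m$ in~$D^4$ whose complement has fundamental group~$\Z$.}
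\smallskip

We will obtain a small presentation matrix by splitting unimodular planes off a large one. For this we use the general position argument of Eisenbud and Evans~\cite{EE}, in the following form.

\smallskip
(D) \emph{Let $X$ be a set of primes of height at most $\delta$ in a Noetherian ring~$R$, closed under passing to smaller primes. Let $v_0,\ldots,v_j \in R^s$ span a space of dimension at least $\delta+1$ over the residue field of every $\p \in X$. Then some vector in $v_0+Rv_1+\ldots+Rv_j$ is non-zero modulo every $\p \in X$.}

\smallskip
To see this, write $\rk_\p$ for the dimension of the span at~$\p$. We lower $j$ step by step to zero, while maintaining
$$\rk_\p \geq \min(j+1,\ \delta+1-\hgt\p) \quad \text{for all } \p \in X.$$
Discarding $v_j$ can violate this only at primes with $\rk_\p=\delta+1-\hgt\p \leq j$. The rank is larger at every prime strictly contained in such a~$\p$. So $\p$ is minimal over an ideal of minors, and there are finitely many such primes. Treat them in order of decreasing height. If discarding $v_j$ would lower the rank at~$\p$, then one of $v_0,\ldots,v_{j-1}$ depends linearly on the rest of these at~$\p$. Add $\lambda v_j$ to it, where $\lambda$ lies in all the primes treated earlier but not in~$\p$. Afterwards $v_j$ can be discarded. This proves~(D).

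\subsection*{Splitting off a plane}
We first work over $\Gamma=\Lambda[z]$, where $z=(1-t)^{-1}$. This is a regular domain of dimension two whose maximal ideals have finite residue fields, and $z+\bar z=1$. Since $\Delta(1)=\pm1$, we have $\Lambda/\Delta=\Gamma/\Delta$. Passing between $\Lambda$ and $\Gamma$ therefore has no effect on modules annihilated by~$\Delta$, or on pairings on such modules.

A \emph{lattice} is a finitely generated projective $\Gamma$-module $L$ with a $\Gamma$-valued Hermitian form~$h$, linear in the first variable and non-singular over~$\Q(t)$. It presents a pairing on $L^\#/L$, where $L^\# \subset L\otimes\Q(t)$ is the dual lattice. The Blanchfield pairing is given by the matrix $(t-1)(V-tV^T)^{-1}$~\cite{FP}, which equals $-(1-t)(1-t^{-1})H_K(t^{-1})^{-1}$. As $1-t$ is a unit in~$\Gamma$, the lattice with matrix $H_K$ presents the Blanchfield pairing. Here we ignore an overall sign and a conjugation, neither of which affects the criterion above.

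Let $L$ be any lattice presenting the Blanchfield pairing. Since $L^\#/L$ has $r$ generators, $h$ has corank at most $r$ modulo every prime. The heart of the proof is the following claim.

\smallskip
(E) \emph{If $L\otimes\Q(t)$ has a totally isotropic subspace of dimension $r+4$, then there is a vector $v \in L$ with $h(v,v)=0$ and $h(v,L)=\Gamma$.}

\smallskip
Let $U$ be the intersection of $L$ with this subspace. The module $L/U$ is torsion-free, hence free at all primes of height at most one. So it is locally free outside a finite set $Z$ of maximal ideals, which we take to be non-empty and invariant under the involution. Let $J$ be the intersection of the ideals in~$Z$, and denote $J$-adic completion by a hat. The ring $\widehat\Gamma$ is a finite product of regular local rings of dimension two. We first solve the problem over~$\widehat\Gamma$, and then approximate.

\smallskip
\emph{Step 1: a hyperbolic pair in $\widehat L$.} For $\m \in Z$, the pairing between $L/\m L$ and $L/\bar\m L$ has rank at least three. If $\m=\bar\m$, it has an isotropic vector outside its radical, since the residue field is finite. If $\m\neq\bar\m$, we can choose one vector outside the radical on each side so that the two are orthogonal. Combining these choices gives $e,f \in \widehat L$ with $h(e,e) \in J\widehat\Gamma$ and $h(e,f)=1$.

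Replacing $e$ by $e-zh(e,e)f$ turns $h(e,e)$ into a multiple of its square. We rescale $f$ to restore $h(e,f)=1$, and repeat. In the limit, $h(e,e)=0$. Replacing $f$ by $f-zh(f,f)e$ makes $f$ isotropic as well. Let $L_1$ be the orthogonal complement of $e$ and $f$ in~$\widehat L$.

\smallskip
\emph{Step 2: an isotropic vector in general position.} Put $U'=\widehat U\cap f^\perp$. The module $\widehat L/U'$ embeds in $\widehat L/\widehat U\oplus\widehat\Gamma$, and hence in a free module. At each prime of $\widehat\Gamma$ of height at most one, $U'$ is thus a direct summand of~$\widehat L$, of rank at least $r+3$. Modulo such a prime, the pairing of $\widehat L$ with $U'$ has rank at least three. Since $f$ is orthogonal to~$U'$, the pairing of $L_1$ with $U'$ has rank at least two.

Record a vector of $\widehat L$ by its pairings with a finite set of generators of~$U'$, and apply (D), with $\delta=1$, to $e$ and generators of~$L_1$. We obtain $y \in L_1$ such that the ideal $h(e+y,U')$ lies in no prime of height at most one. This ideal therefore contains $J^k\widehat\Gamma$ for some~$k$. The vector $w_0=e+y-zh(y,y)f$ satisfies
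$$h(w_0,w_0)=0, \qquad h(w_0,f)=1, \qquad h(w_0,\widehat U)\supset J^k\widehat\Gamma.$$

\smallskip
\emph{Step 3: approximation.} Modulo any prime of $\Gamma$ outside~$Z$, the pairing of $J^{k+1}L$ with $U$ has rank at least four. By (D), with $\delta=2$, there is a vector $w \in L$, congruent to $w_0$ modulo~$J^{k+1}$, such that the ideal $I=h(w,U)$ lies in no prime outside~$Z$. Thus $I$ contains some power of~$J$. The congruence gives $J^k \subset I+J^{k+1}$, and iterating this inclusion yields $J^k \subset I$. Consequently
$$h(w,w) \in J^{k+1} \subset JI=h(w,JU).$$
Choose $u \in JU$ with $h(w,u)=-zh(w,w)$, and put $v=w+u$. Since $U$ is totally isotropic and $z+\bar z=1$, we have $h(v,v)=0$. The ideal $h(v,L)$ contains $h(v,U)=I$, so it lies in no prime outside~$Z$. It lies in no member of $Z$ either, because $v\equiv w_0$ modulo~$J$. This proves~(E).

\smallskip
Choose $v' \in L$ with $h(v,v')=1$. Then $v$ and $v'$ span a unimodular plane that is hyperbolic over~$\Q(t)$. Its orthogonal complement is a lattice that presents the same pairing and has the same Witt class. Starting from $H_K$ and repeating as long as (E) applies, we arrive at a lattice~$L$ of even rank at most $\rho(K)+2(r+3)$.

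\subsection*{Return to $\Lambda$}
We conclude with the usual purity argument for regular rings of dimension two (compare~\cite{CS}). Let $O$ be the localisation of $\Lambda$ at the prime $(t-1)$, so that $\Gamma\cap O=\Lambda$. Diagonalise $L\otimes\Q(t)$ with entries in $\Q[x]$ prime to~$d$. These entries are units in~$O$, so the basis spans a unimodular $O$-lattice~$L_O$.

The intersection $L\cap L_O$ is a finitely generated $\Lambda$-module whose localisations to $\Gamma$ and $O$ are $L$ and~$L_O$. It is the intersection of its localisations at the primes of height one, so it is reflexive. It is therefore projective, because $\Lambda$ has global dimension two, and finitely generated projective $\Lambda$-modules are free~\cite{Sw}. Let $A(t)$ be the matrix of $h$ in a basis.

The determinant of $A$ is a unit in~$O$, and it equals $\Delta$ up to a unit of~$\Gamma$. Hence $\det A=\pm t^i\Delta$, and $A$ presents the Blanchfield pairing over~$\Lambda$. The matrix $A(1)$ is non-singular, and $A$ is Witt equivalent to~$H_K$. So the signature of $A(1)$ equals $\sigma_\omega(K)$ for $\omega$ close to~$1$, which is zero. The theorem of Feller and Lewark now gives
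$$2g_t(K) \leq \rho(K)+2r+6.$$

\section{Proof of Theorem~\ref{thm-smooth}: Average smooth 4-genus}

We follow the idea of~\cite{BKLMR}, also used in~\cite{CLMR}, of cutting the knot into short summands and cancelling mirror pairs. We spend only one saddle on each cut, and we take the summands nearly as long as the number of available words permits. The notation is that of Section~\ref{sec-sig}.

Fix $0<\epsilon<1$. Let $\ell$ be the largest even integer with $\mu\ell \leq (1-\epsilon)\log_qN$, and let $j$ be the largest even integer with $j(\ell+1) \leq m_-$. In the plumbing for $K=K(b_1,\ldots,b_M)$, cut the annuli with numbers $\ell+1,2(\ell+1),\ldots,j(\ell+1)$, each along a co-core disjoint from the plumbing squares. Each cut is an oriented saddle move on the boundary. It turns the annulus into a disc, which joins the plumbings on its two sides by a boundary connected sum. We obtain a smooth cobordism of genus $j/2$ from $K$ to
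$$K(w_1)\#\cdots\#K(w_j)\#K(w'),$$
where the $w_i$ are disjoint blocks of length~$\ell$, and $w'$ has even length $O(N^{3/5})$. Since 2-bridge knots are invertible, each sum $K(w)\#K(-w)$ is ribbon. If $Y$ of the blocks $w_i$ remain after removing as many pairs $w,-w$ as possible, then
$$g_4(K) \leq \frac j2+\frac{\ell Y}{2}+O(N^{3/5}).$$

We estimate $\E Y$ without conditioning on~$G$. Call a word of length $\ell$ \emph{light} if its size is at most $(1-\epsilon/2)\log_qN$. By Chernoff's bound, a block fails to be light with probability $O(N^{-\eta})$, for some $\eta>0$ depending on~$\epsilon$. Each light word has probability at least $N^{-1+\epsilon/2}$, so there are at most $N^{1-\epsilon/2}$ light shapes.

Now condition on the shapes. If a shape occurs $i$ times, then on average at most $3\sqrt i$ of these blocks remain unpaired, by~\eqref{eq-subg}. Summing over the light shapes with the Cauchy--Schwarz inequality gives
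$$\E Y \leq 3\sqrt{jN^{1-\epsilon/2}}+O(jN^{-\eta})=O\bigl(N^{1-\epsilon/4}+N^{1-\eta}\bigr).$$
Since $\PP(G) \to 1/2\mu$, the same order of bound holds for $\E(Y \mid G)$. Therefore
$$\langle g_4 \rangle_N \leq \frac j2+o\Bigl(\frac{N}{\log N}\Bigr)=\frac{1+o(1)}{2(1-\epsilon)}\cdot\frac{N}{\log_qN}.$$
As $\epsilon$ is arbitrary, Theorem~\ref{thm-smooth} follows.

\end{document}
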